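\documentclass{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\YY}{\mathbf Y}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{A Variational Characterization of the Catenoid in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 49Q05}

\begin{document}
\begin{abstract}
We show that, for $2\leq n\leq 5$, a marginally stable piece of the catenoid is the unique minimal hypersurface of least area spanning a slab in $\Real^{n+1}$. Nothing is assumed about topology, embeddedness or boundary regularity. We also show, in every dimension, that if a minimal hypersurface joins two closed hypersurfaces lying in parallel hyperplanes, then a catenoid joins the coaxial round spheres that have the same areas. Both results come from a sharp inequality for the angle at which a minimal hypersurface crosses two parallel hyperplanes.
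\end{abstract}
\maketitle

\section{Introduction}
Fix $n\geq 2$, put $m=n-1$ and write the points of $\Real^{n+1}$ as $x=(x',x_{n+1})$. The $n$-dimensional catenoid is the minimal hypersurface
\begin{equation*}
Cat=\set{|x'|=r(x_{n+1})}\subset\Real^{n+1},
\end{equation*}
where $r$ is the even function, defined on a maximal interval $(-T,T)$, with
\begin{equation}\label{ProfileEqn}
r(0)=1,\qquad 1+(r')^2=r^{2m},\qquad r''=m\,r^{2m-1}.
\end{equation}
When $n=2$ one has $r=\cosh$, while $T<\infty$ for $n\geq3$.

The catenoid is extremal in several senses among minimal surfaces that join two parallel planes in $\Real^3$. R. Osserman and M. Schiffer \cite{OS} proved a convexity inequality for lengths of curves in minimal annuli, and used it to determine which pairs of boundary lengths such annuli can have. J. Bernstein and C. Breiner \cite{BB} extended this to surfaces of any genus with one boundary curve in each plane. They also proved that a marginally stable piece of the catenoid has least area among embedded minimal annuli spanning a slab, and conjectured that the restriction to embedded annuli is unnecessary. J. Choe and B. Daniel \cite{CD} allowed arbitrary genus under a hypothesis on the orientation of the level curves, and E. Matinpour \cite{Ma} studied immersed annuli. These arguments rely on complex analysis. An alternative proposed in \cite[Appendix B]{BB} rests on the ovals conjecture, recently proved by D. Suragan \cite{Su}, but it too is specific to surfaces; see also \cite{LY}. For $n\geq3$ the obstructions known to us, from the cone theorem \cite{Di} to the recent work of V. Tkachev \cite{Tk}, measure a cross section by an enclosing ball or by the mean width of its convex hull. Neither quantity bounds area from below.

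In this note, we obtain the area estimates in higher dimensions. Let $\Omega$ be the open slab between two horizontal hyperplanes $P_-$ and $P_+$. Denote by $\mathcal M(\Omega)$ the class of non-empty smooth minimal hypersurfaces that are properly immersed in $\Omega$. An element $\Sigma$ of this class may be disconnected or non-orientable, may have infinite topology and need not extend continuously to $\partial\Omega$. We write $\Sigma_t=\Sigma\cap\set{x_{n+1}=t}$, count all measures with multiplicity, and set $\omega=\Hh^m(\mathbb S^m)$.

To describe the model, take $z\in(-T,T)$ and let
\begin{equation*}
v_z(s)=r(s)-(s-z)r'(s).
\end{equation*}
As $v_z(z)>0$ and $v_z'=-(s-z)r''$, this function has exactly two zeros, $s_-(z)<z<s_+(z)$. They are the heights at which cones with vertex $(0,z)$ are tangent to $Cat$. They are continuous and increasing in $z$, and $s_-(z)=-s_+(-z)<0$. The piece of $Cat$ between these heights is marginally stable, because dilation about $(0,z)$ induces on it a positive Jacobi field that vanishes on the boundary. Put $s_0=s_+(0)$ and let $C_{MS}\in\mathcal M(\Omega)$ be a translated and rescaled copy of $Cat\cap\set{|x_{n+1}|<s_0}$.

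\begin{thm}\label{MainThm}
If $2\leq n\leq5$, then every $\Sigma\in\mathcal M(\Omega)$ satisfies
\begin{equation}\label{AreaIneq}
\Hh^n(\Sigma)\geq\Hh^n(C_{MS}),
\end{equation}
and equality holds only for horizontal translates of $C_{MS}$. If $n\geq6$, then $\Hh^n(\Sigma)\geq\frac35\Hh^n(C_{MS})$.
\end{thm}

For $n=2$ this is the conjecture of \cite{BB}, for proper immersions. For $n\geq3$ we are not aware of an earlier proof of \eqref{AreaIneq}, even for hypersurfaces with convex cross sections. The bound $n\leq5$ enters only through a convexity property of the function $r$, Lemma \ref{ProfileLem}. We have not been able to remove it, but expect the following.

\begin{conj}
The inequality \eqref{AreaIneq}, together with its case of equality, holds for all $n\geq2$.
\end{conj}

For the area of the boundary we obtain the sharp result in every dimension. Suppose that the boundary of a bounded $\Sigma\in\mathcal M(\Omega)$ is enclosed by hypersurfaces of $P_\pm$ with areas $L_\pm$. We show in Theorem \ref{NoSpanThm} that the coaxial spheres in $P_\pm$ with areas $L_\pm$ then bound a piece of a catenoid.

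Both theorems follow from one inequality, which holds for all $n$. Where $\nabla_\Sigma x_{n+1}\neq0$, define $\tau\in[0,T)$ by
\begin{equation*}
r(\tau)^m\,|\nabla_\Sigma x_{n+1}|=1.
\end{equation*}
Thus $\tau$ is the height at which $Cat$ has the same inclination as $\Sigma$. Let
\begin{equation*}
\varphi_z(s)=\begin{cases}0&s\leq z,\\ \big((s-z)/r(s)\big)^m& z\leq s\leq s_+(z),\\ r'(s_+(z))^{-m}& s\geq s_+(z).\end{cases}
\end{equation*}
This function is continuous and non-decreasing. Indeed, on $(z,s_+(z))$,
\begin{equation}\label{PhiDeriv}
\varphi_z'=\frac{m\,v_z}{(s-z)\,r}\,\varphi_z.
\end{equation}

\begin{thm}\label{SecondThm}
Let $n\geq 2$ and $\Sigma\in\mathcal M(\Omega)$, and suppose that the intersection of $\Sigma$ with each closed slab in $\Omega$ is compact. If $t_-<t_+$ are regular values of $x_{n+1}$ on $\Sigma$ and $z\in(-T,T)$, then
\begin{equation}\label{KeyIneq}
\bigg(\frac1\omega\int_{\Sigma_{t_+}}\varphi_z(\tau)\,d\Hh^m\bigg)^{1/m}+\bigg(\frac1\omega\int_{\Sigma_{t_-}}\varphi_{-z}(\tau)\,d\Hh^m\bigg)^{1/m}\geq t_+-t_-.
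\end{equation}
\end{thm}

On $Cat$ equality holds whenever $\max(z,0)\leq t_+\leq s_+(z)$ and $s_-(z)\leq t_-\leq\min(z,0)$. If $\Sigma$ is vertical along $\Sigma_0$, then taking $z=0$ and letting $t_\pm=\pm t\to0$ gives the Willmore--Chen inequality $\int_{\Sigma_0}|H/m|^m\geq\omega$ of \cite{Ch}. So \eqref{KeyIneq} is a form of that inequality for slabs of finite width.

The idea of the proof is the following. To each vertical axis $\set{x'=a}$ we assign the scale $w(a)$ of the smallest catenoidal funnel about that axis through which one can descend along $\Sigma$. This is a mountain pass value, and it turns out to be a supersolution of an elliptic equation $\Div\YY(\nabla w)=0$ on $\Real^n$. We then compare the flux of $\YY(\nabla w)$ near $\Sigma_{t_+}$ with its flux at infinity. Some of the ingredients have precedents. Tkachev \cite{Tk} derives a viscosity inequality for the support functions of the sections $\Sigma_t$. The index bound at a mountain pass is classical \cite{Ho}. The scheme is modelled on the Heintze--Karcher argument \cite{HK}, with parallel hypersurfaces replaced by sums of $\Sigma$ and a catenoid; sums of minimal surfaces appear in \cite{RT}.

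Sections \ref{FunnelSec} and \ref{BoundSec} are devoted to Theorem \ref{SecondThm}. Assuming it, and two calculus lemmas from Appendix \ref{ProfileApp}, we can already prove the area bound.

\begin{proof}[Proof of Theorem \ref{MainThm}]
Normalize so that $\Omega=\set{|x_{n+1}|<s_0}$ and $C_{MS}=Cat\cap\Omega$. Put $f=r^{2m}$ and $\alpha_z=r^m\varphi_z$. By \eqref{ProfileEqn} we have $(rr')'=nf-1$. As $r(s_0)=s_0r'(s_0)$, this gives $n\int_0^{s_0}f=s_0f(s_0)$. Hence
\begin{equation}\label{CatArea}
\Hh^n(C_{MS})=2\omega\int_0^{s_0}f=\frac{2\omega}{n}s_0f(s_0),\qquad \int_0^{s_0}\Big(f(c)-\frac{c}{m}f'(c)\Big)dc=0.
\end{equation}

We may assume that $\Hh^n(\Sigma)<\infty$. The monotonicity formula then shows that $\Sigma$ meets closed slabs in $\Omega$ in compact sets. On a regular level $\Sigma_t$ consider the measure $d\mu=|\nabla_\Sigma x_{n+1}|\,d\Hh^m$. Its total mass is the flux $F$, which does not depend on $t$ because $x_{n+1}$ is harmonic. We have $\varphi_z(\tau)\,d\Hh^m=\alpha_z(\tau)\,d\mu$, and by the co-area formula
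\begin{equation*}
\Hh^n(\Sigma)\geq\int_{-s_0}^{s_0}\Lambda(t)\,dt,\qquad \Lambda(t)=\int_{\Sigma_t}f(\tau)\,d\mu .
\end{equation*}

Suppose $n\leq5$. For $c\in(0,s_0)$ define $\tilde c$ by $f(c)+f(\tilde c)=1+f(s_0)$. The involution $c\mapsto\tilde c$ preserves the measure $f'(c)\,dc$. Lemma \ref{ProfileLem} provides a step function $z=z(c)$, with $z(\tilde c)=-z(c)$ and $z<c<s_+(z)$, such that
\begin{equation}\label{TangentIneq}
f(s)\geq f(c)+\frac{f'(c)}{m(c-z)^{m-1}}\big(\alpha_z(s)-(c-z)^m\big)\qquad\text{for all }s\in[0,T),
\end{equation}
with equality only at $s=c$. Define $J_\pm(c)\geq0$ by $\omega J_\pm(c)^m=\int_{\Sigma_{\pm c}}\alpha_{z(c)}(\tau)\,d\mu$. Integrating \eqref{TangentIneq} over $\Sigma_{\pm c}$ and using the convexity of $J\mapsto J^m$ gives
\begin{equation}\label{LevelIneq}
\Lambda(\pm c)\geq\omega f+(F-\omega)\Big(f-\frac{c-z}{m}f'\Big)+\omega f'\big(J_\pm-(c-z)\big),
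\end{equation}
where the right hand side is evaluated at $c$. Now integrate over $(0,s_0)$ and add the two choices of sign. The first term contributes $\Hh^n(C_{MS})$. The second contributes zero, by \eqref{CatArea} and because $\int zf'\,dc=0$. Theorem \ref{SecondThm}, applied to the levels $c$ and $-\tilde c$ with parameter $z(c)$, says that
\begin{equation}\label{PairIneq}
J_+(c)+J_-(\tilde c)\geq c+\tilde c=\big(c-z(c)\big)+\big(\tilde c-z(\tilde c)\big).
\end{equation}
So the third term contributes a non-negative amount, and \eqref{AreaIneq} follows.

If equality holds, then for almost every $c$ we have $\tau\equiv c$ on $\Sigma_{\pm c}$, and \eqref{PairIneq} is an equality. The first fact gives $J_\pm=(F/\omega)^{1/m}(c-z)$, so the second gives $F=\omega$. By continuity, $|\nabla_\Sigma x_{n+1}|=r(x_{n+1})^{-m}$ on all of $\Sigma$. In particular, $\Sigma$ is vertical along $\Sigma_0$, $\Hh^m(\Sigma_0)=\omega$, and the normal curvature of $\Sigma$ in the vertical direction is $\pm m$ along $\Sigma_0$. By minimality, $\Sigma_0\subset\Real^n$ has mean curvature $|H|=m$. The equality case of the Willmore--Chen inequality \cite{Ch} shows that $\Sigma_0$ is a single unit sphere; for $m=1$ this is immediate. Each component of $\Sigma$ meets $\Sigma_0$, by the maximum principle, and $\Sigma$ is tangent to a translate of $Cat$ along this sphere. By unique continuation, $\Sigma$ is a translate of $C_{MS}$.

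Finally, suppose $n\geq6$. Lemma \ref{LargeLem} gives $f\geq\kappa\alpha_0$ with $\kappa=\frac35f(s_0)s_0^{-m}$. Theorem \ref{SecondThm} with $z=0$ then gives $\Lambda(c)+\Lambda(-c)\geq2\kappa\omega c^m$. Integrate and use \eqref{CatArea}.
\end{proof}

\section{Descending through a catenoid}\label{FunnelSec}
Throughout this section and the next, $\Sigma$, $t_\pm$ and $z$ are as in Theorem \ref{SecondThm}. We abbreviate $s_+=s_+(z)$, $v=v_z$, $\varphi=\varphi_z$ and $\gamma=r'(s_+)$. Let
\begin{equation*}
M=\Sigma\cap\set{t_-\leq x_{n+1}\leq t_+},\qquad\partial_\pm M=\Sigma_{t_\pm}.
\end{equation*}
This is a compact manifold with boundary. By the maximum principle, each of its components meets both $\partial_+M$ and $\partial_-M$. We call $\delta=t_+-x_{n+1}$ the \emph{depth}, and write $\sigma\subset\Real^n$ for the image of $\partial_+M$ under $x\mapsto x'$.

\subsection{Funnels}
For $\delta\geq0$ and $\lambda>0$ set
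\begin{equation*}
P(\delta,\lambda)=\begin{cases}\lambda\,r(z+\delta/\lambda)&\delta\leq\lambda(s_+-z),\\ \gamma\,\delta&\delta\geq\lambda(s_+-z).\end{cases}
\end{equation*}
This is the profile of a catenoid of scale $\lambda$, continued by a tangent cone that does not depend on $\lambda$. The function $P$ is $C^1$ and satisfies $P\geq\lambda$. For $\delta<\lambda(s_+-z)$ we have $P>\gamma\delta$ and, with $s=z+\delta/\lambda$,
\begin{equation}\label{PDerivs}
P_\delta=r'(s),\qquad P_\lambda=v(s)>0,\qquad \nabla^2P=\frac{r''(s)}{\lambda}\big(d\delta-(s-z)\,d\lambda\big)^2.
\end{equation}
For $a\in\Real^n\setminus\sigma$ define the \emph{funnel} and the \emph{target} by
\begin{align*}
U(a,\lambda)&=\set{x\in M:|x'-a|<P(\delta(x),\lambda)},\\
Z(a)&=\set{x\in M:|x'-a|<\gamma\,\delta(x)}\cup\partial_-M.
\end{align*}
The funnels are open in $M$ and increase with $\lambda$.

\begin{lem}\label{ComponentLem}
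Every component of $U(a,\lambda)$ meets $\partial_+M$ or $Z(a)$.
\end{lem}
\begin{proof}
Suppose that a component $W$ meets neither, and let $\lambda'<\lambda$ be the infimum of those $\nu>0$ for which $W$ meets $U(a,\nu)$. A point of $W\cap U(a,\nu)$ is not in $Z(a)$. So it has depth less than $\nu(s_+-z)$ and lies within distance $O(\nu)$ of $(a,t_+)$. As $a\notin\sigma$, it follows that $\lambda'>0$ and that
\begin{equation*}
K=\set{x\in\overline W:\ \delta\leq\lambda'(s_+-z),\ |x'-a|\leq P(\delta,\lambda')}
\end{equation*}
is non-empty. On $K$ we have $P(\delta,\lambda')<P(\delta,\lambda)$, so $K$ is a compact subset of $W$. The function $G=|x'-a|-P(\delta,\lambda')$ is non-negative on $W$ and vanishes on $K$.

Let $x_0$ be a point of $K$ of least depth. It is an interior point of $M$, so $\Sigma$ is tangent there to the catenoid $|x'-a|=\lambda'r(z+\delta/\lambda')$. Near $x_0$, write both minimal hypersurfaces as graphs over a cylinder about the axis $\set{x'=a}$. Where $\delta<\delta(x_0)$, the difference of the graphing functions is $G$ and is positive. It vanishes together with its gradient at $x_0$. This contradicts the Hopf boundary point lemma.
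\end{proof}

\subsection{The mountain pass function}
For $a\in\Real^n\setminus\sigma$ let
\begin{equation*}
w_0(a)=\inf\set{\lambda>0:\ U(a,\lambda)\text{ contains a path from }\partial_+M\text{ to }Z(a)},
\end{equation*}
and let $w$ be the lower semicontinuous envelope of $w_0$. From $P(0,\lambda)=\lambda r(z)$ and $P\geq\lambda$ we get
\begin{equation}\label{wBounds}
\dist(a,\sigma)/r(z)\leq w(a)\leq\max_M|x'-a|.
\end{equation}
We call $x\in M$ a \emph{pass over $a$} if, with $\lambda=w(a)$ and $s=z+\delta(x)/\lambda$,
\begin{enumerate}
\item $s<s_+$ and $|x'-a|=\lambda r(s)$;
\item $x$ is a critical point of $|x'-a|-P(\delta,\lambda)$, restricted to $\partial M$ if $x\in\partial M$.
\end{enumerate}
The \emph{direction} of the pass is $N=(a-x')/|a-x'|$, and its \emph{strength} is
\begin{equation}\label{Strength}
\varphi(s)=\big(\delta(x)/|x'-a|\big)^m.
\end{equation}
As $s$ runs through $[z,s_+)$, the number $1/v(s)$ increases from $1/r(z)$ to $\infty$. We may therefore define a continuous map $\YY:\Real^n\to\Real^n$ by $\YY(q)=0$ for $|q|\leq1/r(z)$ and
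\begin{equation*}
\YY\big(N/v(s)\big)=\varphi(s)N\qquad\text{for }|N|=1,\ z\leq s<s_+.
\end{equation*}
For $|q|>1/r(z)$ it is smooth, and $D\YY$ is symmetric and positive definite.

We show that $w$ is a viscosity supersolution of $\Div\YY(\nabla w)=0$. Minimality enters through the following fact about trace-free forms. We identify quadratic forms with symmetric matrices, and the \emph{index} of a form is its number of negative eigenvalues.

\begin{lem}\label{AlgLem}
Let $A$ and $V$ be quadratic forms on $\Real^n$ with $\tr A=0$, and let $C$ be a positive multiple of $\mathrm{diag}(1,\ldots,1,-m)$. If the form
\begin{equation*}
Q(\xi,\beta)=C(\xi-\beta)+A(\xi)-V(\beta)
\end{equation*}
on $\Real^n\times\Real^n$ has index at most one, then $\tr V\leq0$.
\end{lem}
\begin{proof}
We may take $C=\mathrm{diag}(1,\ldots,1,-m)$. Put $B=A+C$, so that $\tr B=0$ and $Q=B(\xi)-2\,C\xi\cdot\beta+(C-V)(\beta)$. If $B=0$, then $Q$ has index $n\geq2$. So $B$ has exactly one negative eigenvalue; let $e_0$ be a unit eigenvector for it. If $Be=0$ with $e\neq0$, then $Q$ has positive determinant on the span of $(e_0,0)$, $(e,0)$ and $(0,Ce)$, and so has index two there. Hence the other eigenvalues $b_1,\ldots,b_m$ of $B$ are positive, and the negative one is $-\sum b_i$.

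The index of $Q$ is that of $B$ plus that of the Schur complement $C-V-CB^{-1}C$. So this complement is non-negative. Let $e_i$ be the remaining orthonormal eigenvectors of $B$. Since $1\leq|Ce|\leq m$ for unit vectors $e$,
\begin{equation*}
-\tr V\geq\tr(CB^{-1}C)=\sum_{i=1}^m\frac{|Ce_i|^2}{b_i}-\frac{|Ce_0|^2}{\sum b_i}\geq\sum_{i=1}^m\frac1{b_i}-\frac{m^2}{\sum b_i}\geq0,
\end{equation*}
by the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{ViscProp}
Let $u$ be smooth near $a_0\notin\sigma$, with $u\leq w$ and $u(a_0)=w(a_0)$. Then there is a pass over $a_0$ for which $\nabla u(a_0)=N/v(s)$. If $s>z$, then $\Div\YY(\nabla u)\leq0$ at $a_0$.
\end{prop}
\begin{proof}
Let $O$ be a small ball about $a_0$ on which $0<u\leq w$, and put
\begin{equation*}
g(x,a)=|x'-a|-P(\delta(x),u(a)),\qquad\mathcal U=\set{g<0}\subset M\times O.
\end{equation*}
A path in $U(a,u(a))$ also lies in a slightly smaller funnel, and $u\leq w_0$. So no component of $U(a,u(a))$ meets both $\partial_+M$ and $Z(a)$. By Lemma \ref{ComponentLem}, $\mathcal U$ is then the disjoint union of two sets. The set $\mathcal U_1$ consists of those $(x,a)$ for which $x$ is joined to $\partial_+M$ in $U(a,u(a))$, and $\mathcal U_2$ of those for which $x$ is joined to $Z(a)$. Both sets are open.

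Choose $a_k\to a_0$ and $\lambda_k\to w(a_0)$ so that $U(a_k,\lambda_k)$ contains a path from $\partial_+M$ to $Z(a_k)$. A subsequence of these paths converges in the Hausdorff sense to a compact connected set $\Gamma\subset\set{g(\cdot,a_0)\leq0}$. It meets $\partial_+M$ and also
\begin{equation*}
Z^*=\set{x\in M:|x'-a_0|\leq\gamma\delta}\cup\partial_-M.
\end{equation*}
Say that $x\in\Gamma$ has \emph{type $i$} if $(x,a_0)\in\overline{\mathcal U}$ and all points of $\mathcal U$ near $(x,a_0)$ lie in $\mathcal U_i$. Call $x$ \emph{regular} if it has a type, and this type is $1$ if $x\in\partial_+M$ and $2$ if $x\in Z^*$. If all points of $\Gamma$ were regular, then the type would be a locally constant function on $\Gamma$ taking both values. So there is a point $x_0\in\Gamma$ that is not regular.

Let $S=\partial M$ if $x\in\partial M$, and $S=M$ otherwise. We claim that $x\in\Gamma$ is regular in each of the following cases:
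\begin{enumerate}
\item[(a)] $g(x,a_0)<0$, or $g|_{S\times O}$ has non-zero differential at $(x,a_0)$;
\item[(b)] (a) fails, $x\notin\partial M$, and the Hessian of $g$ at $(x,a_0)$ has index at least two;
\item[(c)] (a) fails, $x\in\partial M$, and $\nabla_a^2g(x,a_0)$ has a negative eigenvalue.
\end{enumerate}
In case (a), $\mathcal U$ is connected in suitable small neighborhoods of $(x,a_0)$, and $\mathcal U\cap(S\times O)$ accumulates at this point. If $|x'-a_0|\leq\gamma\delta(x)$, then $x\in Z(a)$ and $(x,a)\in\mathcal U$ for some $a$ arbitrarily near $a_0$. So $x$ is regular.

If (a) fails, then $g=0$ and $\nabla_ag=N-P_\lambda\nabla u=0$ at $(x,a_0)$. Hence $P_\lambda>0$. This means that $g$ is smooth near $(x,a_0)$ and that $|x'-a_0|>\gamma\delta(x)$. Choose coordinates $(y,\zeta)$ centered at $(x,a_0)$ so that $g$ is strictly concave in $\zeta$. In case (b) we take $\zeta\in\Real^2$, and in case (c) we take $\zeta\in\Real$ to be a linear coordinate on $O$. For small $\rho$ and a small connected neighborhood $D$ of $y=0$, we have $D\times\set{|\zeta|=\rho}\subset\mathcal U$. By concavity, each point of $\mathcal U$ in $D\times\set{|\zeta|\leq\rho}$ is joined to this set by a segment on which $g$ does not increase. In case (b) the set is connected. In case (c) it has two components, and each contains a point $(x,a)$ with $x\in\partial M$. The claim follows.

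None of the three cases holds at $x_0$. Thus $x_0$ is a pass over $a_0$ and $\nabla u=N/v(s)$. Assume $s>z$ and put $d=|x_0'-a_0|=\lambda r(s)$. Let $E_1,\ldots,E_m$ be an orthonormal basis of $N^\perp\subset\Real^n$, and parameterize variations of $a$ by
\begin{equation*}
\dot a=\sum_{i=1}^m\beta_iE_i-\frac{v}{(s-z)r^m}\,\beta_nN,\qquad\beta\in\Real^n.
\end{equation*}
Here $r$ and $v$ are evaluated at $s$. Define
\begin{equation*}
V(\beta)=v\,\nabla^2u(\dot a,\dot a),\qquad C=d^{-1}\mathrm{diag}(1,\ldots,1,-m).
\end{equation*}
If $x_0\notin\partial M$, then $(-N,r')$ is normal to $\Sigma$ at $x_0$. So $E_1,\ldots,E_m$ and $E_n=r^{-m}(r'N,1)$ form an orthonormal basis of $T_{x_0}\Sigma$. By \eqref{PDerivs} and the identity $r''/(\lambda r^{2m})=m/d$, the Hessian of $g$ in the direction $(\sum\xi_iE_i,\dot a)$ is
\begin{equation*}
\frac1d\sum_{i=1}^m(\xi_i-\beta_i)^2-\frac md(\xi_n-\beta_n)^2+A(\xi)-V(\beta).
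\end{equation*}
Here $A$ is a multiple of the second fundamental form of $\Sigma$, so it is trace-free. As (b) fails, Lemma \ref{AlgLem} gives $\tr V\leq0$. If $x_0\in\partial M$, the same computation with $\xi=0$ gives $\nabla_a^2g=C-V$. This is non-negative because (c) fails, so again $\tr V\leq0$.

Finally, $(1/v)'=(s-z)r''/v^2$. Together with \eqref{PhiDeriv} and $rr''=mr^{2m}$, this gives
\begin{equation*}
\Div\YY(\nabla u)=\varphi v\sum_{i=1}^m\nabla^2u(E_i,E_i)+\frac{\varphi v^3}{(s-z)^2r^{2m}}\nabla^2u(N,N)=\varphi\tr V\leq0.\qedhere
\end{equation*}
\end{proof}

\section{The bound on the level sets}\label{BoundSec}
We now integrate the inequality of Proposition \ref{ViscProp}. This requires an understanding of the passes over points far from $\sigma$ and over points close to it.

For $\vartheta\in\mathbb S^m$ let
\begin{equation*}
\ell_\vartheta(x)=\vartheta\cdot x'-r'(z)\,x_{n+1},\qquad c(\vartheta)=\sup_\Gamma\min_\Gamma\ell_\vartheta,
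\end{equation*}
where $\Gamma$ runs over the paths in $M$ from $\partial_+M$ to $\partial_-M$. By a \emph{critical point} of $\ell_\vartheta$ we mean a point of $M$ that is critical for its restriction to $\Sigma$ or to $\partial M$. Call $z$ \emph{generic} if, for almost every $\vartheta$, any two critical points of $\ell_\vartheta$ with the same critical value have the same image in $\Real^{n+1}$.

\begin{lem}\label{FarLem}
Almost every $z$ is generic. If $z$ is generic, then for almost every $\vartheta$ the function $\ell_\vartheta$ has critical points with value $c(\vartheta)$, and they have a common height $t(\vartheta)$. Moreover, if $x_k$ is a pass over $a_k$, with $|a_k|\to\infty$ and $a_k/|a_k|\to\vartheta$, then the heights of the $x_k$ converge to $t(\vartheta)$.
\end{lem}
\begin{proof}
By Sard's theorem, for almost every $\xi\in\Real^{n+1}$ the restrictions of $\xi\cdot x$ to $\Sigma$ and to $\partial M$ are Morse functions. Their critical points lie on countably many smooth local branches $x_j(\xi)$, and the critical value $c_j(\xi)=\xi\cdot x_j(\xi)$ has gradient $x_j(\xi)$. The gradients of $c_i$ and $c_j$ agree almost everywhere on $\set{c_i=c_j}$. The first claim now follows from homogeneity and Fubini's theorem, as $r''>0$.

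Suppose $|a|\to\infty$, $a/|a|\to\vartheta$ and $\lambda\to\infty$. Then, in $C^1(M)$,
\begin{equation*}
|x'-a|-P(\delta,\lambda)=\kappa(a,\lambda)-\ell_\vartheta+o(1),\qquad\kappa(a,\lambda)=|a|-\lambda r(z)-r'(z)t_+,
\end{equation*}
and $Z(a)=\partial_-M$ once $|a|$ is large. By \eqref{wBounds} and the definition of $w_0$, we get $\kappa(a,w_0(a))\to c(\vartheta)$. This holds along every such sequence of points $a$, so it holds for $w$ too. Hence every limit point of the $x_k$ is a critical point of $\ell_\vartheta$ with value $c(\vartheta)$. Such sequences $x_k$ exist, since $w$ can be touched from below at a dense set of points.
\end{proof}

For $a\in\Real^n$ let $y(a)$ be the upper limit of the strengths of passes over points $b$, as $b\to a$ with $b=a$ allowed. This function is upper semicontinuous, and $y\leq\gamma^{-m}$.

\begin{prop}\label{FluxProp}
Let $z$ be generic. If $\eta\geq0$ is a Lipschitz function on $\Real^n$ that vanishes near $\sigma$ and equals $1$ outside a compact set, then
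\begin{equation*}
\int_{\mathbb S^m}\big(t_+-t(\vartheta)\big)^m\,d\vartheta\leq\int_{\Real^n}y\,|\nabla\eta|.
\end{equation*}
\end{prop}
\begin{proof}
Extend $w$ by zero on $\sigma$ and form the infimal convolution (cf. \cite{CIL})
\begin{equation*}
w_\epsilon(a)=\min_{b\in\Real^n}\Big(w(b)+\frac{|a-b|^2}{2\epsilon}\Big).
\end{equation*}
This function is locally Lipschitz and semiconcave. Fix a compact set $K\subset\Real^n\setminus\sigma$. For $a\in K$ and $\epsilon$ small, a minimizer $b$ satisfies $|b-a|=O(\sqrt\epsilon)$, and so $b\notin\sigma$. The function $b'\mapsto w_\epsilon(a+b'-b)-|a-b|^2/2\epsilon$ touches $w$ from below at $b$. By Alexandrov's theorem and Proposition \ref{ViscProp}, the following hold for almost every $a\in K$:
\begin{enumerate}
\item $\YY(\nabla w_\epsilon(a))$ is the strength times the direction of a pass over $b$;
\item $\tr\big(D\YY(\nabla w_\epsilon)\nabla^2w_\epsilon\big)\leq0$ at $a$, provided $\YY(\nabla w_\epsilon(a))\neq0$.
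\end{enumerate}
We claim that
\begin{equation}\label{WeakIneq}
\int\YY(\nabla w_\epsilon)\cdot\nabla\psi\geq0\qquad\text{for Lipschitz }\psi\geq0\text{ supported in }K.
\end{equation}
As $\YY$ need not be $C^1$, we truncate it. For $\kappa>0$ let $\chi$ be a smooth convex function that vanishes near $0$ and equals $j-\kappa$ for $j\geq2\kappa$. Then $|j\chi'(j)-\chi(j)|\leq\kappa$. The map $\YY_\kappa(q)=\chi(|\YY(q)|)\,q/|q|$ is smooth, with $D\YY_\kappa\geq0$. By (2), almost everywhere in $K$,
\begin{equation*}
\tr\big(D\YY_\kappa(\nabla w_\epsilon)\nabla^2w_\epsilon\big)\leq m\,r(z)\,\kappa\,|\nabla^2w_\epsilon|.
\end{equation*}
Now mollify $w_\epsilon$. By semiconcavity, the divergences of the corresponding smooth vector fields are uniformly bounded above on $K$, and they converge almost everywhere to the left hand side. Fatou's lemma gives
\begin{equation*}
-\int\YY_\kappa(\nabla w_\epsilon)\cdot\nabla\psi\leq m\,r(z)\,\kappa\int\psi\,|\nabla^2w_\epsilon|.
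\end{equation*}
The pointwise Hessian of a semiconcave function is locally integrable, so \eqref{WeakIneq} follows on letting $\kappa\to0$.

For large $R$ take $\psi=\eta\cdot\min\big(1,(2-|a|/R)_+\big)$. Then \eqref{WeakIneq} becomes
\begin{equation*}
\int_1^2\int_{\mathbb S^m}(R\rho)^m\,\YY\big(\nabla w_\epsilon(R\rho\vartheta)\big)\cdot\vartheta\,d\vartheta\,d\rho\leq\int|\YY(\nabla w_\epsilon)|\,|\nabla\eta|.
\end{equation*}
By (1) and Fatou's lemma, we may choose $\epsilon=\epsilon(R)$ so that the right hand side is at most $\int y|\nabla\eta|+1/R$ and $|b-a|\leq1$ for $a$ in the support of $\psi$. Let $R\to\infty$ through the integers. By (1), \eqref{Strength} and Lemma \ref{FarLem}, the integrand on the left is eventually non-negative and converges almost everywhere to $(t_+-t(\vartheta))^m$. One more application of Fatou's lemma completes the proof.
\end{proof}

\begin{lem}\label{NearLem}
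If $b\in\sigma$, then $y(b)\leq\max\set{\varphi(\tau(x)):x\in\partial_+M,\ x'=b}$.
\end{lem}
\begin{proof}
We may assume that some $x\in\partial_+M$ with $x'=b$ has $\tau(x)<s_+$, as otherwise the right hand side is $\gamma^{-m}$. Follow the path of steepest descent from $x$. Its initial horizontal speed, per unit of depth, is $r'(\tau(x))<\gamma$. So for $a$ near $b$ it enters $Z(a)$ before leaving a ball of radius $O(|a-b|)$ about $(a,t_+)$. As $P\geq\lambda$, it follows that $w(a)=O(|a-b|)$.

Hence, as $a\to b$, the passes over $a$ accumulate only at points of $\partial_+M$ lying over $b$. A pass on $\partial_+M$ has strength zero. At a pass in the interior of $M$, the hypersurface $\Sigma$ is tangent to the catenoid, so $|s|=\tau$ and $\varphi(s)\leq\varphi(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SecondThm}]
Both sides of \eqref{KeyIneq} are continuous in $z$ and in the regular values $t_\pm$. The pairs of points of $\Sigma$ with the same image but different tangent hyperplanes form an $m$-dimensional manifold. This manifold meets all but countably many levels in sets of zero $\Hh^m$-measure. We may therefore assume that, at almost every point of $\Sigma_{t_\pm}$, all sheets of $\Sigma$ through that point have the same $\tau$. We may also assume that $z$ is generic.

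Let $D$ be the unbounded component of $\Real^n\setminus\sigma$. Apply Proposition \ref{FluxProp} with $\eta=\min\big(1,(\dist(a,\sigma)/\rho-1)_+\big)$ on $D$ and $\eta=0$ elsewhere. Then $|\nabla\eta|\leq1/\rho$, and $\nabla\eta=0$ outside the collar $D\cap\set{\rho\leq\dist(\cdot,\sigma)\leq2\rho}$. Each point of the collar has the form $b+\rho'N$, where $b\in\sigma$ is a nearest point and $N$ is a unit vector normal to all $k(b)$ sheets of $\partial_+M$ through $b$.

Let $e(b)\leq2$ be the number of vectors $N$ that occur in this way for a given $b$. If $e(b)=2$, then the segment from $b-\rho N$ to $b+\rho N$ has both ends in $D$ and meets the closed immersed hypersurface $\partial_+M$ transversally in $k(b)$ points. So $k(b)$ is even. Thus $e\leq k$ in all cases. The normal exponential map of $\partial_+M$ has Jacobian $1+O(\rho)$, and it reaches $b+\rho'N$ from each of the $k(b)$ sheets. The area formula gives
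\begin{equation*}
\int y\,|\nabla\eta|\leq\big(1+O(\rho)\big)\int_{\partial_+M}\ \sup_{|a-x'|\leq2\rho}y(a)\ d\Hh^m(x).
\end{equation*}
Letting $\rho\to0$ and using Lemma \ref{NearLem}, we obtain
\begin{equation*}
\int_{\mathbb S^m}\big(t_+-t(\vartheta)\big)^m d\vartheta\leq\int_{\Sigma_{t_+}}\varphi_z(\tau)\,d\Hh^m.
\end{equation*}
Now reflect $\Sigma$ in a horizontal hyperplane and replace $z$ by $-z$. Up to an additive constant, this changes neither $\ell_\vartheta$, as a function on $M$, nor $c(\vartheta)$. So the same critical points are selected, and
\begin{equation*}
\int_{\mathbb S^m}\big(t(\vartheta)-t_-\big)^m d\vartheta\leq\int_{\Sigma_{t_-}}\varphi_{-z}(\tau)\,d\Hh^m.
\end{equation*}
The triangle inequality in $L^m(\mathbb S^m)$ now gives \eqref{KeyIneq}.
\end{proof}

\section{Sharp non-existence result}\label{NoSpanSec}
Two closed hypersurfaces of $P_-$ and $P_+$ cannot be joined by a minimal hypersurface if their areas are small compared with the width of the slab. Proposition \ref{FluxProp} determines the exact threshold.

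\begin{thm}\label{NoSpanThm}
Let $n\geq2$ and let $\Sigma\in\mathcal M(\Omega)$ be bounded. Let $E_\pm\subset P_\pm$ be compact smooth domains, possibly disconnected, that contain $\overline\Sigma\cap P_\pm$, and let $L_\pm\geq\Hh^m(\partial E_\pm)$. Then the coaxial round spheres in $P_\pm$ of areas $L_\pm$ bound a piece of a catenoid. Moreover,
\begin{equation*}
L_++L_-\geq\Hh^m(\partial C_{MS}).
\end{equation*}
\end{thm}

In particular, suppose $\Sigma$ is the interior of a compact minimal hypersurface with embedded boundary. Then one may take for $L_\pm$ the area of $\partial\Sigma\cap P_\pm$, by letting $E_\pm$ be the complement in $P_\pm$ of the unbounded component of $P_\pm\setminus\partial\Sigma$. So the pairs of boundary areas attained by such hypersurfaces are exactly those attained by catenoids.

\begin{proof}
Let $h$ be the width of $\Omega$ and define $R_\pm$ by $L_\pm=\omega R_\pm^m$. Regard $E_\pm$ as subsets of $\Real^n$, and let $E_\pm'$ be slightly larger parallel domains. If the regular levels $t_\pm$ are close enough to $P_\pm$, then $\Sigma_{t_\pm}$ projects into the interior of $E'_\pm$. For generic $z$, apply Proposition \ref{FluxProp} with $\eta=\min(1,\dist(\cdot,E'_+)/\rho)$ and let $\rho\to0$. As $y\leq\gamma^{-m}$, this gives
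\begin{equation*}
\int_{\mathbb S^m}\big(t_+-t(\vartheta)\big)^m d\vartheta\leq\frac{\Hh^m(\partial E_+')}{r'(s_+(z))^m}.
\end{equation*}
Reflection gives the corresponding bound for $t(\vartheta)-t_-$. We combine the two as before and then pass to the limit. By continuity in $z$,
\begin{equation}\label{ConeIneq}
\frac{R_+}{r'(s_+(z))}+\frac{R_-}{|r'(s_-(z))|}\geq h\qquad\text{for all }z\in(-T,T).
\end{equation}
The boundary spheres of $C_{MS}$ have radius $\frac h2r'(s_0)$. So the last claim follows from the case $z=0$ and the convexity of $R\mapsto R^m$.

The ratio $r(s_+(z))/r(s_-(z))$ tends to $\infty$ as $z\to T$ and to $0$ as $z\to-T$. Choose $z$ so that it equals $R_+/R_-$, and write $R_\pm=\lambda r(s_\pm)$. As $v_z(s_\pm)=0$, the inequality \eqref{ConeIneq} reads $h\leq\lambda(s_+-s_-)$. For $0<\nu\leq\lambda$, consider the piece of $\nu\,Cat$ that contains the neck and has boundary radii $R_\pm$. Its height is continuous in $\nu$, equals $\lambda(s_+-s_-)$ at $\nu=\lambda$, and tends to zero with $\nu$. Hence it equals $h$ for some $\nu$.
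\end{proof}

\begin{rem}
If $R_\pm$ are the radii of coaxial balls containing the boundary, then \eqref{ConeIneq} is a form of the cone theorem (cf. \cite{OS,Di}). The point is that they may be taken to be area radii. For $n=2$, Theorem \ref{NoSpanThm} contains the non-existence statements of \cite[Section 4]{BB} and the bound by perimeters of convex hulls in \cite[Theorem D]{Tk}. For $n\geq3$ it is stronger than a comparison of mean widths, since the ball has the largest surface area among convex bodies of given mean width. Those papers also treat the case of equality when $n=2$; we do not address it for Theorem \ref{NoSpanThm}.
\end{rem}

\appendix
\section{Two lemmas on the profile curve}\label{ProfileApp}
We prove the two facts about $r$ that were used for Theorem \ref{MainThm}. Recall that $f=r^{2m}$ and $\alpha_z=r^m\varphi_z$, and that $f(c)+f(\tilde c)=1+f(s_0)$. Write $p=r'$, so that $f=1+p^2$ and $p(c)^2+p(\tilde c)^2=p(s_0)^2$.

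\begin{lem}\label{ProfileLem}
If $2\leq n\leq5$, then there is a step function $z(c)$ on $(0,s_0)$, with $z(\tilde c)=-z(c)$ and $z(c)<c<s_+(z(c))$, for which \eqref{TangentIneq} holds, with equality only at $s=c$.
\end{lem}
\begin{proof}
Call $(c,z)$ \emph{admissible} if $z<c<s_+(z)$ and \eqref{TangentIneq} holds with equality only at $s=c$. For $s>\max(z,0)$ the function $\alpha_z$ is $C^1$ and increasing, so we may view $f$ as a function of $\alpha_z$. The right hand side of \eqref{TangentIneq} is then the tangent line at $c$. For $s\geq s_+(z)$, $f$ is a multiple of $\alpha_z^2$. For $s<s_+(z)$ we have $\alpha_z=(s-z)^m$, and $f$ is strictly convex in $\alpha_z$ wherever
\begin{equation}\label{ConvexCond}
s-z>(m-1)\frac{f'}{f''}=\frac{(m-1)\,rp}{(3m-1)p^2+m}.
\end{equation}
This gives a first criterion.
\begin{enumerate}
\item[(i)] If $z<0<c<s_+(z)$ and \eqref{ConvexCond} holds on $(0,s_+(z))$, then $(c,z)$ is admissible.
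\end{enumerate}
For a second one, put $D=m(f-1)/f'=rp/(2f)$ and $G(s)=s-D(s)$. Then $G(0)=0$ and
\begin{equation*}
G'=\frac{(m+1)p^2-(m-2)}{2f}.
\end{equation*}
\begin{enumerate}
\item[(ii)] If $z\geq0$, $0<c<s_0$ and $G(c)>z$, then $(c,z)$ is admissible.
\end{enumerate}
Indeed, there is an $s_*\in[z,c)$ with $G<z$ on $(z,s_*)$, and with $G>z$ and $G'>0$ beyond $s_*$. The condition $G'>0$ is equivalent to $D>(m-1)f'/f''$. So \eqref{ConvexCond} holds for $s>s_*$, and $f$ is strictly convex there. This suffices if $s_*=0$. Otherwise, the quotient $(f-1)/\alpha_z$ decreases on $(z,s_*)$ and is stationary at $s_*$. Hence $f$ lies above its tangent line at $s_*$ on all of $[0,s_*]$, and on that interval this line lies strictly above the tangent line at $c$. This proves (ii).

If $m\leq2$, then $G>0$ on $(0,T)$ and we take $z\equiv0$. If $m=3$ or $4$, we put $z_1=0.152$ and take
\begin{equation*}
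z(c)=\begin{cases}-z_1& p(c)^2<3,\\ \ \ z_1& p(\tilde c)^2<3,\\ \ \ 0&\text{otherwise.}\end{cases}
\end{equation*}
With $\theta=\arctan p$ we have $m\,ds=r\,d\theta$ and $r=(\sec\theta)^{1/m}$. Integrating the bounds $1+\theta^2/2m\leq r\leq1+(\sec\theta-1)/m$ gives
\begin{equation*}
\frac{\theta}{m}+\frac{\theta^3}{6m^2}\leq s\leq\frac{(m-1)\theta+\operatorname{arcsinh}p}{m^2}.
\end{equation*}
We obtain the following values, where $r$ and $D$ are correct to within $10^{-4}$.
\begin{center}
\begin{tabular}{cc|cccc}
$m$&$p^2$&$r$&$D$&$s\geq$&$s\leq$\\ \hline
3&3&1.2599&0.2728&0.3703&0.3791\\
3&6&1.3831&0.2420&0.4250&0.4439\\
3&9&1.4678&0.2202&0.4524&0.4797\\
4&3&1.1892&0.2575&0.2737&0.2787\\
4&11&1.3643&0.1885&0.3412&0.3593\\
4&14&1.4029&0.1750&0.3508&0.3725
\end{tabular}
\end{center}
In the third and sixth rows $sp<r$. So $p(s_0)^2>9$ for $m=3$ and $p(s_0)^2>14$ for $m=4$. In particular, $z(c)$ is well defined, and $z(c)=z_1$ only if $p(c)^2>6$, respectively $p(c)^2>11$. In the second and fifth rows $G>z_1$, and in the first and fourth rows $G>0$. As $G$ increases once it is positive, (ii) covers the cases $z(c)=z_1$ and $z(c)=0$.

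It remains to check (i) for $z=-z_1$. In the first and fourth rows $(s+z_1)p<r$, so $c<s_+(-z_1)$ whenever $p(c)^2<3$. Next, at $p=6$ we have $sp>2>r$, so $p<6$ on $(0,s_0)$. As $r''$ is increasing, $s\geq p/r''=rp/(mf)$. Therefore, on $(0,s_0)$,
\begin{align*}
\frac{(m-1)rp}{(3m-1)p^2+m}-s&\leq\frac{r\big(m(m-2)+(m^2-4m+1)p^2\big)}{mf}\cdot\frac{p}{(3m-1)p^2+m}\\
&\leq\frac{(m-2)p}{(3m-1)p^2+m}\leq\frac{m-2}{2\sqrt{m(3m-1)}}\leq\frac1{\sqrt{44}}<z_1.
\end{align*}
For the second inequality we used $r(3-2p^2)\leq3f$ when $m=3$, and $r(8+p^2)\leq8(1+p^2/8)^2\leq8f$ when $m=4$ and $p<6$. As $s_+(-z_1)<s_0$, this proves \eqref{ConvexCond} on the required interval.
\end{proof}

\begin{lem}\label{LargeLem}
If $n\geq6$, then $f(s)\geq\frac35f(s_0)s_0^{-m}\alpha_0(s)$ for all $s\in[0,T)$.
\end{lem}
\begin{proof}
The quotient $\alpha_0/f$ decreases for $s\geq s_0$, so assume $s\leq s_0$ and put $X=r(s_0)/r(s)$. The function $p/r^m$ is increasing and $p(s_0)=r(s_0)/s_0$. Hence
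\begin{equation*}
s_0-s=\int_{r(s)}^{r(s_0)}\frac{dr}{p}\geq s_0\,r(s_0)^{m-1}\int_{r(s)}^{r(s_0)}\frac{dr}{r^m}=s_0\,\frac{X^{m-1}-1}{m-1}.
\end{equation*}
It follows that
\begin{equation*}
\frac{\alpha_0(s)f(s_0)}{f(s)\,s_0^m}=\Big(\frac{X^2s}{s_0}\Big)^m\leq\Big(\frac{X^2(m-X^{m-1})}{m-1}\Big)^m\leq\Big(\frac{2m}{m+1}\Big)^{\frac{2m}{m-1}}\Big(\frac m{m+1}\Big)^m,
\end{equation*}
the maximum occurring at $X^{m-1}=2m/(m+1)$. The first factor on the right is at most $4$, because $-\log j\leq2(1-j)\log2$ for $j=\frac{m+1}{2m}\in[\frac12,1]$. For $m\geq5$ the second is at most $(5/6)^5$, and $4(5/6)^5<5/3$.
\end{proof}

\end{document}
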